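\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper, margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{Enumeration of three-manifolds and Masur--Veech volumes}
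\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A lens space is described by two simple closed curves on a torus. Up to
homeomorphism, there are asymptotically $\frac{3}{4\pi^2}N^2$ lens
spaces for which the curves cross at most $N$ times.

We solve the analogous counting problem in every genus $g\ge 2$. The
number of closed orientable $3$-manifolds having a genus $g$ Heegaard
diagram with at most $N$ crossings is asymptotic to $C_gN^{6g-6}$, where
$C_g$ is an explicit rational multiple of $\pi^{6-6g}$. For example,
$C_2=27/(5120\,\pi^6)$. We prove that the finite covers of a manifold
chosen uniformly in this set follow, in the limit, the law of Dunfield
and Thurston. We also obtain exact asymptotics when manifolds are
ordered by the Teichm\"uller distance of the gluing.

The proof identifies Heegaard diagrams with square-tiled surfaces. For
almost all of them, minimality of the diagram amounts to linear
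inequalities on the horizontal and on the vertical saddle connections,
and these two sets of conditions are asymptotically independent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lens spaces}
Two simple closed curves on a torus, crossing $p$ times, determine a
lens space $L(p,q)$. Here $q$ is an invertible residue modulo $p$, and
the homeomorphism type remembers $q$ up to sign and inversion. There are
asymptotically $\frac{3}{\pi^2}N^2$ pairs $(p,q)$ with $p\le N$, and
very few of them satisfy $q^2\equiv\pm1 \pmod p$. So the number of lens
spaces with $p\le N$ is asymptotic to $\frac{3}{4\pi^2}N^2$.

This count is easy because a solid torus has only one meridian. A
handlebody of higher genus has infinitely many systems of meridians, so
every Heegaard splitting has infinitely many diagrams. Moreover, one
manifold may have several splittings.

\subsection{Manifolds of higher Heegaard genus}
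N.~Dunfield and W.~Thurston~\cite[Section~2]{DT} discussed the problem
of ordering $3$-manifolds by a complexity and describing a uniformly
chosen one. Minimal descriptions of a manifold are hard to recognize, so
they sampled descriptions instead: they glued two handlebodies by a
random walk in the mapping class group. They determined the law of the
finite covers in this model. J.~Maher~\cite{Maher} proved that the
resulting manifold is hyperbolic with probability tending to one, and
W.~Sawin and M.~Wood~\cite{SW} found the large genus limit of the law of
finite covers. Models based on measured laminations were studied by
N.~Dunfield and D.~Thurston~\cite{DDT} and by M.~Lustig and
Y.~Moriah~\cite{LM}.

The closest earlier work on manifolds themselves is that of S.~Han,
W.~Yang and Y.~Zou~\cite{HYZ}; see also~\cite{WZ} for a model based on
Dehn surgery. They order manifolds by the least Teichm\"uller distance
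$R$ of a gluing map. They determine the growth $e^{(6g-6)R}$ up to
multiplicative constants and prove that hyperbolic manifolds are
exponentially generic. Bounds up to constants do not give the
frequency of a property that is neither generic nor negligible, such as
having a double cover. To our knowledge, no asymptotic equivalent for
the number of manifolds of a given Heegaard genus $g\ge2$ was known.

We find such an equivalent for the classical ordering by the number of
crossings of a diagram, with an explicit constant, and also for the
ordering of~\cite{HYZ}. In both cases the finite covers have a limit
law, and it is the law found in~\cite{DT}. Our method gives no rate of
convergence.

\subsection{Technique of the proofs}
The starting idea is the one by which V.~Delecroix, \'E.~Goujard,
P.~Zograf and A.~Zorich count higher genus meanders in~\cite{DGZZ3}. A
filling pair of multicurves is dual to a square-tiled surface, that is,
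to an integer point in the moduli space $\cQ_g$ of quadratic
differentials. The topological types of the two multicurves are
uncorrelated~\cite{DGZZ1}, so the count is governed by the square of a
one-sided contribution divided by the Masur--Veech volume of $\cQ_g$.

Applied to Heegaard diagrams, this counts descriptions. To count
manifolds we have to select the minimal diagram of each of them. We show
that for almost all diagrams the minimization splits into two separate
problems, one for each handlebody. Each of these is solved by finitely
many linear inequalities on lengths of saddle connections. Such
inequalities are not covered by the non-correlation theorem
of~\cite{DGZZ1}, and we prove a version which includes all the metric
data (Theorem~\ref{th:independence}).

Several ingredients are borrowed. Identifying a limit of counting
measures by ergodicity is M.~Mirzakhani's method~\cite{Mir}, developed
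in~\cite{DGZZ1} and~\cite{ES}. Our use of unique ergodicity
follows~\cite{KM} and~\cite{Hempel}. The criterion for minimality on one
side is a metric form of the classical results of J.~H.~C.~Whitehead
and H.~Zieschang~\cite{Wh},~\cite{Zi}. Related equidistribution theorems
are known for orbits in Teichm\"uller space~\cite{ABEM} and for critical
graphs of Jenkins--Strebel differentials~\cite{AHC}.

\subsection{Structure of the paper}
The definitions and results are given in Section~\ref{s:results}.
Section~\ref{s:background} states the theorems that we quote.
Section~\ref{s:dictionary} translates Heegaard diagrams into flat
geometry, and Section~\ref{s:independence} proves the independence of
their two sides. The main results are derived in
Section~\ref{s:proofs}. The constants in genus two are evaluated in
Section~\ref{s:genus2}.

\section{Heegaard diagrams, taut graphs and three-manifolds}
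\label{s:results}

Let $S$ be a closed oriented surface of genus $g\ge2$. We put
\[
d=6g-6,\qquad e_2=2,\qquad e_g=1\ \text{ for } g\ge3 .
\]
The center of the mapping class group of $S$ has order $e_g$ and
preserves every isotopy class of simple closed curves. We write $\Mod$
for the quotient of the mapping class group by its center, and
$\Mod^\pm$ when reversal of orientation is allowed. The geometric
intersection number is denoted by $i$.

\subsection{Count of three-manifolds}

\begin{Definition}
A \textit{cut system} is an isotopy class of $g$ disjoint, unordered and
unoriented simple closed curves on $S$ with connected complement. A
\textit{Heegaard diagram} is an ordered pair $(a,b)$ of cut systems,
considered up to $\Mod$. It has $i(a,b)$ \textit{crossings}.
\end{Definition}

A cut system determines a handlebody in which its curves bound discs, so
a diagram determines a closed orientable $3$-manifold $M$. Exchanging
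$a$ and $b$, or reversing the orientation of $S$, does not change the
homeomorphism type of $M$. We call the resulting four diagrams, which may
coincide, the \textit{symmetric copies} of $(a,b)$. A diagram is
\textit{minimal} if no genus $g$ diagram of the same manifold has fewer
crossings. Let $\cM_g(N)$ be the set of homeomorphism types of
unoriented manifolds having a genus $g$ diagram with at most $N$
crossings.

\begin{Definition}
\label{def:taut}
A \textit{paired graph} is a connected ribbon graph of genus zero, with
all valences at least three, whose $2g$ faces are grouped into $g$ pairs
$\{f_j^+,f_j^-\}$. A \textit{metric} on it assigns positive lengths to
the edges so that $f_j^+$ and $f_j^-$ have the same perimeter $w_j$ for
every $j$. The metric is \textit{taut} if, for every $j$, each embedded
cycle separating $f_j^+$ from $f_j^-$ has length at least $w_j$.
\end{Definition}

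For a trivalent paired graph $Y$, the equalities of perimeters define a
linear space of dimension $5g-6$. Let $d\ell$ be the Lebesgue measure on
it for which the integer solutions have covolume one. Let $\Delta_Y$ be
the polytope of metrics with $w_1+\dots+w_g\le1$, and let
$\Delta_Y^{\mathrm{taut}}$ be the polytope of taut ones. We set
\begin{equation}
\label{eq:u:tau}
u_g=\sum_Y\frac1{|\Aut Y|}\int_{\Delta_Y}w_1\cdots w_g\,d\ell,
\qquad
\tau_g=\sum_Y\frac1{|\Aut Y|}\int_{\Delta_Y^{\mathrm{taut}}}w_1\cdots w_g\,d\ell .
\end{equation}
The sums run over the finitely many trivalent paired graphs, and
automorphisms preserve the orientation and the pairing. Both numbers are
rational, being integrals of a polynomial over rational polytopes.
Finally, we set
\begin{equation}
\label{eq:v}
v_g=\frac{\Vol\cQ_g}{2^{d}\cdot 2d\cdot(4g-4)!}\,,
\end{equation}
where $\Vol\cQ_g$ is the Masur--Veech volume, normalized as
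in~\cite{DGZZ2},~\cite{DGZZ3}. It is a rational multiple of $\pi^d$,
computed in~\cite{DGZZ2}.

\begin{Theorem}
\label{th:count}
For every $g\ge2$ we have
\begin{equation}
\label{eq:main}
\card\cM_g(N)=C_g\,N^{6g-6}+o(N^{6g-6})\quad\text{as }N\to\infty,
\qquad\text{where}\quad C_g=\frac{e_g}{4}\cdot\frac{\tau_g^2}{v_g}\,.
\end{equation}
The constant $C_g$ is a positive rational multiple of $\pi^{6-6g}$. In
genus two,
\begin{equation}
\label{eq:C2}
C_2=\frac{27}{5120\,\pi^6}\,.
\end{equation}
All but $o(N^{6g-6})$ of these manifolds are hyperbolic, have Heegaard
genus exactly $g$, and have a single minimal diagram up to symmetric
copies.
\end{Theorem}

\begin{Theorem}
\label{th:minimal}
Among the genus $g$ diagrams with at most $N$ crossings, the proportion
of minimal ones tends to $(\tau_g/u_g)^2$ as $N\to\infty$. For $g=2$ the
limit is $9/256$.
\end{Theorem}

Both theorems are proved in Section~\ref{s:proofs}, except for the
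numerical values, which are computed in Section~\ref{s:genus2}.

\subsection{Asymptotic distribution of finite covers}
From now on we fix a cut system $\alpha=\alpha_1\cup\dots\cup\alpha_g$.
For $\phi\in\Mod$, let $M_\phi$ be the manifold with diagram
$(\alpha,\phi\alpha)$. We consider invariants $I$ of unoriented
$3$-manifolds for which the map $\phi\mapsto I(M_\phi)$ factors through
a finite quotient $G$ of $\Mod$. The group $H_1(M;\Z/m\Z)$ is such an
invariant. So is the number of epimorphisms from $\pi_1M$ to a given
finite group $K$, since it is determined by the action of $\phi$ on the
conjugacy classes of homomorphisms $\pi_1S\to K$.

\begin{Theorem}
\label{th:covers}
Let $I$ and $G$ be as above, and let $M$ be uniformly distributed in
$\cM_g(N)$. As $N\to\infty$, the law of $I(M)$ converges to the law of
$I(M_\phi)$ when the image of $\phi$ is uniformly distributed in $G$.
\end{Theorem}

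This is the limit law of the random walk model of~\cite{DT}. The
probabilities computed there are therefore densities of sets of
homeomorphism types.

\begin{Example}
Let $p$ be a prime. We have $H_1(M_\phi;\F_p)=0$ exactly when $\alpha$
and $\phi\alpha$ span transverse Lagrangian subspaces of $H_1(S;\F_p)$.
There are $\prod_{j=1}^g(p^j+1)$ Lagrangian subspaces, and
$p^{g(g+1)/2}$ of them are transverse to a given one. Hence the
proportion of manifolds in $\cM_g(N)$ with $H_1(M;\F_p)=0$ tends to
$\prod_{j=1}^g(1+p^{-j})^{-1}$. In genus two, the proportion having a
connected double cover tends to $7/15$. Letting $p\to\infty$ shows that
almost all manifolds in $\cM_g(N)$ are rational homology spheres.
\end{Example}

\subsection{Count by Teichm\"uller distance}
Fix a point $X$ in the Teichm\"uller space of $S$, and let $\dist$ be
the Teichm\"uller distance (one half of the logarithm of the
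dilatation). Following~\cite{HYZ}, define
\[
t_X(M)=\min\{\dist(X,\phi X)\ :\ M_\phi\text{ is homeomorphic to }M\}.
\]

\begin{Theorem}
\label{th:teich}
There is a constant $C_{g,X}>0$, given by~\eqref{eq:CgX}, such that the
number of homeomorphism types with $t_X(M)\le R$ is asymptotic to
$C_{g,X}\,e^{(6g-6)R}$ as $R\to\infty$. The conclusion of
Theorem~\ref{th:covers} also holds for the uniform distribution on this
set.
\end{Theorem}

Theorems~\ref{th:covers} and~\ref{th:teich} are proved at the end of
Section~\ref{s:proofs}.

\section{Measured laminations and Heegaard splittings}
\label{s:background}

\subsection{Thurston measure}
Let $\ML$ be the space of measured laminations on $S$, identified with
the space of measured foliations; see~\cite{FLP},~\cite{PH}. The group
$\Mod^\pm$ acts faithfully on it. The form $i$ is continuous and
homogeneous in each variable, and a sequence converges in $\ML$ if and
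only if its intersection numbers with all curves converge. We write
$[x]$ for the projective class of $x\neq0$, and $\|x\|$ for the length
of $x$ in a fixed hyperbolic metric.

The \textit{Thurston measure} $\mu$ is the limit of
$L^{-d}\sum_\beta\delta_{\beta/L}$, where $\beta$ runs over the integer
multicurves. In particular, for every compact set $B\subset\ML$,
\begin{equation}
\label{eq:compact}
\limsup_{L\to\infty}L^{-d}\card\{\text{integer multicurves in }LB\}\le\mu(B).
\end{equation}

We call $x$ \textit{uniquely ergodic} if it intersects every curve and
if $i(x,z)=0$ implies $z\in\R_{\ge0}\,x$. Almost every $x$ is uniquely
ergodic, by~\cite{Mas82} and~\cite{Veech}.

\begin{Theorem}[Masur~\cite{Mas85}]
\label{th:ergodic}
Every finite index subgroup of $\Mod$ acts ergodically on $(\ML,\mu)$.
\end{Theorem}

The statement is usually given for the whole group, so we recall why it
holds for a subgroup $\Lambda$ of finite index. Let $A\subset\ML$ be
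$\Lambda$-invariant. Consider the marked quadratic differentials of area
one whose horizontal foliation lies in $A$. Modulo $\Lambda$, they form
a horocycle-invariant set in a space of finite Masur--Veech volume. By
the Mautner phenomenon this set is invariant under
$\operatorname{SL}_2(\R)$, up to measure zero. Invariance under the
diagonal subgroup shows that $A$ is a cone up to measure zero.
Invariance under rotation then gives $\mathbf 1_A(x)=\mathbf 1_A(y)$ for
$\mu\otimes\mu$-almost all $(x,y)$. So $A$ is null or conull.

\subsection{Count of square-tiled surfaces}
A filling pair of multicurves in minimal position is dual to a
square-tiled surface with one square for each crossing. The two
multicurves are the cores of its horizontal and vertical bands of
squares; see~\cite[Section~4]{DGZZ3}. Count each surface with weight
$1/|\Aut|$. Then the number of square-tiled surfaces in $\cQ_g$ with at
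most $N$ squares is asymptotic to $v_gN^d$. Formula~\eqref{eq:v}
accounts for the conventions of~\cite{DGZZ2}, where the zeroes are
labeled and the bound is $2N$.

Suppose that the horizontal multicurve is a cut system. The surface is
then obtained from a paired graph with an integer metric by attaching
$g$ cylinders of height one, the $j$-th of them in one of $w_j$ ways.
The weighted number of such surfaces is thus asymptotic to $u_gN^d$, and
that of the taut ones to $\tau_gN^d$.

\begin{Theorem}[{\cite[Theorem~6.4]{Mir}, \cite[Theorem~1.22]{DGZZ2}}]
\label{th:mirzakhani}
As $L\to\infty$, the measures $L^{-d}\sum_\beta\delta_{\beta/L}$, where
$\beta$ runs over the cut systems, converge weakly to $\rho\,\mu$, with
$\rho=u_g/v_g$.
\end{Theorem}

The convergence is due to Mirzakhani. The value of $\rho$ comes from the
proportionality between frequencies of multicurves and contributions to
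the Masur--Veech volume, proved in~\cite{DGZZ2} and in~\cite{AH}.

\subsection{Handlebodies}
Let $H$ be the handlebody determined by $\alpha$. A \textit{meridian} is
an essential simple closed curve on $S$ which bounds a disc in $H$, and
a \textit{cut system of $H$} is a cut system made of meridians. Let
$\cD\subset\ML$ be the closure of the set of positive multiples of
meridians. Let $\cH\subset\Mod$ be the group of classes extending to
$H$; it acts transitively on the cut systems of $H$.

\begin{Theorem}[Kerckhoff~\cite{Ker90}, Gadre~\cite{Gadre}]
\label{th:kerckhoff}
We have $\mu(\cD)=0$.
\end{Theorem}

The \textit{Hempel distance} of $(\alpha,\phi\alpha)$ is the distance,
in the curve graph of $S$, between the set of meridians and its image
under $\phi$.

\begin{Theorem}[Hempel~\cite{Hempel}, Scharlemann--Tomova~\cite{ST}]
\label{th:distance}
If the Hempel distance of $(\alpha,\phi\alpha)$ exceeds $2g$, then
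$M_\phi$ is hyperbolic, and every Heegaard surface of genus at most $g$
in $M_\phi$ is isotopic to $S$.
\end{Theorem}

The first assertion uses geometrization. By the second, every genus $g$
diagram of such a manifold is a symmetric copy of $(a,\phi b)$ for some
cut systems $a,b$ of $H$.

\section{Dictionary of Heegaard diagrams}
\label{s:dictionary}

\subsection{Generic laminations}
We call $x\in\ML$ \textit{generic} if it is uniquely ergodic, does not
belong to $\cD$, and has different intersection numbers with different
cut systems.

\begin{Lemma}
\label{lm:generic}
Almost every $x$ is generic. A generic $x$ has trivial stabilizer in
$\Mod^\pm$, and there is $\varepsilon>0$ such that
\begin{equation}
\label{eq:proper}
i(a,x)\ge\varepsilon\|a\|
\end{equation}
whenever $a$ is a meridian or a cut system of $H$. In particular,
$i(a,x)$ attains its minimum over the cut systems of $H$ at a unique cut
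system $a(x)$.
\end{Lemma}

\begin{proof}
Let $a\neq a'$ be cut systems. The functions $i(a,\cdot)$ and
$i(a',\cdot)$ are piecewise linear. If they agreed on a set of positive
measure, they would agree on a nonempty open cone $U$. There is a finite
set $\Phi$ of curves such that a lamination is determined by its
intersection numbers with the curves of $\Phi$; see~\cite[Expos\'e
6]{FLP}. Let $\psi$ be a high power of a pseudo-Anosov class whose
attracting lamination lies in $U$. Then $\psi\Phi\subset U$, so
$\psi^{-1}a=\psi^{-1}a'$, a contradiction. Together with
Theorem~\ref{th:kerckhoff}, this proves that almost every $x$ is
generic.

Let $x$ be generic. If $\psi x=x$, then $i(\psi a,x)=i(a,x)$, so $\psi$
fixes every cut system $a$. Multiples of cut systems are dense in $\ML$
by Theorem~\ref{th:mirzakhani}, hence $\psi=1$. Finally, $i(\cdot,x)$
does not vanish on $\cD\setminus\{0\}$, because $x$ is uniquely ergodic
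and $x\notin\cD$. Compactness gives~\eqref{eq:proper} for meridians, and
additivity gives it for cut systems.
\end{proof}

\subsection{A fundamental cone}
Let $\Gamma\subset\Mod$ and $\Gamma^\pm\subset\Mod^\pm$ be the
stabilizers of $\alpha$. Sending $\phi$ to $(\alpha,\phi\alpha)$
identifies the set of diagrams with $\Gamma\backslash\Mod/\Gamma$. It is
also the set of $\Gamma$-orbits of cut systems.

Suppose that $\alpha$ and $x$ fill $S$. By~\cite{GM}, there is a unique
marked quadratic differential $q(x)$ with horizontal foliation $\alpha$
and vertical foliation $x$, and it depends continuously on $x$. Since
$\Gamma^\pm$ acts properly discontinuously on Teichm\"uller space, it
also acts properly discontinuously on the open set of such $x$.

The flat surface $q(x)$ consists of $g$ horizontal cylinders of height
one, with circumferences $w_j=i(\alpha_j,x)$. Their boundaries form a
paired graph $Y(x)$ with a metric. We call $x$ \textit{taut} if this
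metric is taut.

\begin{Lemma}
\label{lm:cone}
There is an open cone $\Omega\subset\ML$ of laminations filling with
$\alpha$, disjoint from its images under the nontrivial elements of
$\Gamma$, with the following properties.
\begin{enumerate}
\item The set $\Gamma\Omega$ has full measure, and
$\mu(\partial\Omega)=0$.
\item The set $\Omega_1=\{x\in\Omega:i(\alpha,x)\le1\}$ is bounded and
has measure $e_gu_g$. Its taut part has measure $e_g\tau_g$.
\item All but $o(N^d)$ of the $\Gamma$-orbits of cut systems $\beta$
with $i(\alpha,\beta)\le N$ meet $\Omega$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The $\Gamma$-orbit of $x$ is determined by the metric paired graph
$Y(x)$ and by the twists $t_j\in\R/w_j\Z$ of the cylinders, and all such
data occur. The lengths and twists are piecewise linear coordinates, and
they are integers exactly when $x$ is an integer multicurve. Graphs
which are not trivalent correspond to non-principal strata and give
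cones of smaller dimension.

For each trivalent graph $Y$, remove the walls $t_j=0$ and choose an
open polyhedral fundamental domain for the finite group $\Aut Y$. Lift
each of these finitely many domains to $\ML$, and let $\Omega$ be the
union. It is disjoint from its translates because generic points have
trivial stabilizer, and it satisfies~(1).

Lengths and twists are bounded on $\Omega_1$, so this set is bounded. Up
to $o(N^d)$ exceptions, the integer points of $N\Omega_1$ correspond
bijectively to the square-tiled surfaces with at most $N$ squares whose
horizontal multicurve is a cut system. Each of the surfaces so obtained
has $e_g$ automorphisms. This gives~(2).

For~(3), cut $S$ along $\alpha$. A cut system $\beta$ becomes a system
of at most $N$ arcs and at most $g$ closed curves. Up to homeomorphism
of the cut surface, and after merging parallel arcs, there are finitely
many such systems. Dehn twists along $\alpha_j$ make the twisting at
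$\alpha_j$ at most $i(\alpha_j,\beta)$. Hence each orbit meets $(N+1)B$
for a fixed compact set $B$. An orbit missing $\Omega$ therefore meets
$(N+1)(B\setminus\Gamma\Omega)$. The set $B\setminus\Gamma\Omega$ is
compact and null, and we conclude by~\eqref{eq:compact}.
\end{proof}

\subsection{Minimality on one side}

\begin{Proposition}
\label{pr:taut}
Let $\alpha$ and $x$ fill $S$. Then $\alpha$ minimizes $i(\cdot,x)$
among the cut systems of $H$ if and only if $x$ is taut.
\end{Proposition}

\begin{proof}
For a path $c$ on the flat surface $q(x)$, let $\ell(c)$ be its total
horizontal variation. For a simple closed curve, $i(c,x)$ is the infimum
of $\ell$ over its isotopy class. We take $\alpha_j$ to be the core of
the $j$-th cylinder.

Suppose that an embedded cycle of $Y(x)$ separates $f_j^+$ from $f_j^-$
and has length less than $w_j$. Replacing $\alpha_j$ by this cycle gives
a cut system of $H$ having smaller intersection with $x$.

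Conversely, suppose that $x$ is taut. The kernel of
$H_1(S;\F_2)\to H_1(H;\F_2)$ has basis $\alpha_1,\dots,\alpha_g$. For a
loop $c$ on $S$ which is null-homotopic in $H$, let
$\kappa_j(c)\in\F_2$ be the coordinates of its class. We claim that
\begin{equation}
\label{eq:claim}
\kappa_j(c)=1\quad\Longrightarrow\quad\ell(c)\ge w_j .
\end{equation}
We may assume that $c$ crosses $\alpha$ vertically, and we argue by
induction on the number of crossings.

If there are no crossings, project $c$ vertically to $Y(x)$, which
preserves $\ell$. Modulo two, the projection is a sum of edge-disjoint
embedded cycles of total length at most $\ell(c)$. One of them has
$\kappa_j=1$, which means that it separates $f_j^+$ from $f_j^-$.
Tautness gives~\eqref{eq:claim}.

Otherwise, $c$ defines a nonconstant closed path in the tree dual to the
discs bounded by $\alpha$ in the universal cover of $H$. The image of
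this path has at least two leaves. Hence $c$ contains two different arcs
$\omega_1,\omega_2$ between consecutive crossings, each of which starts
and ends on the same side of one curve of $\alpha$.

Let $\omega$ be one of them, with endpoints on $\alpha_k$. These points
divide $\alpha_k$ into arcs $s$ and $s'$. The loops $\omega\cup s$ and
$\omega\cup s'$ can be pushed off $\alpha$ vertically, and their classes
differ by $\alpha_k$. Choose the notation so that
$\kappa_k(\omega\cup s')=1$. The case without crossings gives
\[
\ell(\omega)+\ell(s')\ge w_k=\ell(s)+\ell(s'),
\qquad\text{that is,}\qquad \ell(s)\le\ell(\omega).
\]
Replace $\omega$ by $s$ and push $s$ vertically to the other side of
$\alpha_k$. The new loop $c'$ is null-homotopic in $H$, has two fewer
crossings, and satisfies $\ell(c')\le\ell(c)$. If $\kappa_j(c')=1$, we
are done by induction. If not, then $\kappa_j(\omega\cup s)=1$, and so
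$w_j\le\ell(\omega)+\ell(s)\le2\ell(\omega)$. When this second case
occurs for both $\omega_1$ and $\omega_2$, we obtain
$\ell(c)\ge\ell(\omega_1)+\ell(\omega_2)\ge w_j$. This
proves~\eqref{eq:claim}.

Now let $a_1,\dots,a_g$ be a cut system of $H$. The matrix
$\big(\kappa_j(a_k)\big)$ is invertible, so after renumbering the $a_k$
we have $\kappa_j(a_j)=1$ for all $j$. By~\eqref{eq:claim},
$\sum_j i(a_j,x)\ge\sum_jw_j=i(\alpha,x)$.
\end{proof}

By Lemma~\ref{lm:generic} and Proposition~\ref{pr:taut}, the
$\cH$-orbit of almost every lamination contains a taut one. Hence
$\tau_g>0$.

\section{Independence of the two sides of a diagram}
\label{s:independence}

\subsection{Factorization of intersection numbers}

\begin{Lemma}
\label{lm:rank1}
Let $\phi_k\in\Mod$ and $L_k\to\infty$. Suppose that
$\phi_k\alpha/L_k$ tends to a uniquely ergodic lamination $x$. Suppose
also that $[\phi_k^{-1}a_0]\to[y]$ for some cut system $a_0$, where
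$i(\alpha,y)=1$. Then
\begin{equation}
\label{eq:contract}
\phi_kb_k/L_k\to i(y,b)\,x\qquad\text{whenever }b_k\to b\text{ in }\ML .
\end{equation}
Consequently, there are $\delta_k\to0$ such that for all $a,b\in\ML$
\begin{equation}
\label{eq:rank1}
\big|\,i(a,\phi_kb)/L_k-i(a,x)\,i(y,b)\,\big|\le\delta_k\|a\|\,\|b\|,
\end{equation}
and $[\phi_k^{-1}a]\to[y]$ for every cut system $a$.
\end{Lemma}

\begin{proof}
We have $i(\phi_k^{-1}a_0,\alpha)/L_k\to i(a_0,x)>0$, and therefore
$\phi_k^{-1}a_0/L_k\to i(a_0,x)\,y$. Put $z_k=\phi_kb_k/L_k$. Then
\[
i(z_k,a_0)\to i(a_0,x)\,i(y,b),
\qquad
i(z_k,\phi_k\alpha/L_k)=i(b_k,\alpha)/L_k^2\to0 .
\]
If $\|z_k\|\to\infty$ along a subsequence, a limit $z$ of $z_k/\|z_k\|$
satisfies $i(z,x)=i(z,a_0)=0$. This is impossible for a uniquely ergodic
$x$, so $(z_k)$ is bounded. By the second relation every limit point of
$(z_k)$ is a multiple of $x$, and by the first the factor is $i(y,b)$.
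This proves~\eqref{eq:contract}.

Compactness of the unit sphere and homogeneity give~\eqref{eq:rank1}.
Since $i(a,\phi_kb)=i(\phi_k^{-1}a,b)$, it follows that
$\phi_k^{-1}a/L_k\to i(a,x)\,y$, and $i(a,x)>0$ for a cut system $a$.
\end{proof}

\subsection{Joint equidistribution}
Define
\[
D_N=\{\phi\in\Mod\ :\ \phi\alpha\in\Omega,\ \ \phi^{-1}\alpha\in\Omega,\ \
i(\alpha,\phi\alpha)\le N\}.
\]
This set is invariant under inversion. Multiplying $\phi$ on the left by
$\Gamma$ moves $\phi\alpha$ in its $\Gamma$-orbit and fixes
$\phi^{-1}\alpha$; multiplying on the right does the opposite. So every
diagram has at most one representative in $D_N$. Apply
Lemma~\ref{lm:cone}(3) to both orderings of a diagram. We see that $D_N$
represents all but $o(N^d)$ diagrams with at most $N$ crossings. We also
see that $\phi\mapsto\phi\alpha$ is a bijection from $D_N$ onto all but
$o(N^d)$ of the cut systems in $N\Omega_1$. By
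Theorem~\ref{th:mirzakhani},
\begin{equation}
\label{eq:diagrams}
\card D_N\sim\rho\,\mu(\Omega_1)\,N^d=e_g\,\frac{u_g^2}{v_g}\,N^d .
\end{equation}
This count of diagrams is the direct analog of the count of meanders
in~\cite{DGZZ3}, and it is also a case of~\cite{AH}.

Let $\Sigma=\{x\in\Omega:i(\alpha,x)=1\}$. Let $\sigma$ be the
probability measure on $\Sigma$ obtained by radial projection of
$\mu|_{\Omega_1}$. It has no atoms. The set $T\subset\Sigma$ of taut
laminations has measure
\begin{equation}
\label{eq:sigmaT}
\sigma(T)=\tau_g/u_g .
\end{equation}
To $\phi\in D_N$ we associate
\[
n_\phi=i(\alpha,\phi\alpha),\qquad
x_\phi=\phi\alpha/n_\phi\in\Sigma,\qquad
y_\phi=\phi^{-1}\alpha/n_\phi\in\Sigma .
\]
The point $x_\phi$ records the lengths and twists of the horizontal
cylinder decomposition of the square-tiled surface. The point $y_\phi$
records those of the vertical one.

\begin{Theorem}
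\label{th:independence}
Let $\phi\mapsto\bar\phi$ be a homomorphism from $\Mod$ onto a finite
group $G$, and let $\phi$ be uniformly distributed in $D_N$. As
$N\to\infty$, the quadruple $(n_\phi/N,\,x_\phi,\,y_\phi,\,\bar\phi)$
converges in law to a quadruple $(r,x,y,\gamma)$ of independent random
variables. Here $r^d$ is uniform in $(0,1]$, both $x$ and $y$ have law
$\sigma$, and $\gamma$ is uniform in $G$.
\end{Theorem}

\begin{proof}
Let $f\ge0$ be a continuous function of the projective class, with
compact support in the projectivization of $\Omega$. Consider the
measures
\[
\nu_N=N^{-d}\sum_{\phi\in\Mod}f(\phi^{-1}\alpha)\,
\delta_{(\phi\alpha/N,\ \bar\phi)}
\]
on $\ML\times G$. Let $m$ be the uniform probability measure on $G$. For
any cut system $a$, once $\phi\alpha$ is given, at most one $\phi$
satisfies $\phi^{-1}a\in\Omega$. Hence the measures $\nu_N$ are locally
uniformly bounded, and each weak limit $\nu$ is absolutely continuous
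with respect to $\mu\otimes m$.

We show that $\nu$ is invariant under the diagonal action of every
$\psi\in\Mod$. A change of the summation variable gives
\[
\psi_*\nu_N=N^{-d}\sum_{\phi\in\Mod}f(\phi^{-1}\psi\alpha)\,
\delta_{(\phi\alpha/N,\ \bar\phi)} .
\]
Fix a compact set $B\subset\ML$ and $\varepsilon>0$. In each of the two
sums, only $O(N^d)$ nonzero terms have $\phi\alpha\in NB$. Let
$\mathcal E_N$ be the set of $\phi$ such that
\[
\phi\alpha\in NB,\qquad
|f(\phi^{-1}\alpha)-f(\phi^{-1}\psi\alpha)|>\varepsilon .
\]
It suffices to prove that $\card\mathcal E_N=o(N^d)$.

Let $A\subset B$ be the compact set of limits of sequences
$\phi_k\alpha/N_k$ with $\phi_k\in\mathcal E_{N_k}$ and $N_k\to\infty$.
Take such a sequence. After passing to a subsequence, for $a_0=\alpha$
or for $a_0=\psi\alpha$, the classes $[\phi_k^{-1}a_0]$ converge to a
point $[y]$ of the support of $f$. In particular, $i(\alpha,y)>0$. If
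the limit of $\phi_k\alpha/N_k$ were uniquely ergodic, then by
Lemma~\ref{lm:rank1} both $[\phi_k^{-1}\alpha]$ and
$[\phi_k^{-1}\psi\alpha]$ would tend to $[y]$. This contradicts the
definition of $\mathcal E_N$. Thus $A$ contains no uniquely ergodic
lamination, and $\mu(A)=0$.

The map $\phi\mapsto\phi\alpha/N$ is at most two-to-one on
$\mathcal E_N$. For large $N$ its image lies in any prescribed compact
neighborhood of $A$. So~\eqref{eq:compact} gives
$\card\mathcal E_N=o(N^d)$, and $\nu$ is invariant.

Apply Theorem~\ref{th:ergodic} to the kernel of $\Mod\to G$. The density
of $\nu$ is constant on each copy of $\ML$, and $\Mod$ permutes these
copies transitively. Therefore $\nu=\lambda\,\mu\otimes m$ for some
$\lambda\ge0$. To find $\lambda$, we use the invariance of $D_N$ under
inversion and Theorem~\ref{th:mirzakhani}:
\[
\nu_N(\Omega_1\times G)
=N^{-d}\sum_{\phi\in D_N}f(\phi^{-1}\alpha)
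=N^{-d}\sum_{\phi\in D_N}f(\phi\alpha)
\ \longrightarrow\ \rho\,\mu(\Omega_1)\int f\,d\sigma .
\]
The set $\Omega_1$ is bounded and has null boundary, so
$\lambda=\rho\int f\,d\sigma$ for every limit $\nu$. Hence $\nu_N$
converges.

Restrict to $\Omega_1\times G$ and divide by~\eqref{eq:diagrams}. Since
$\mu$ is homogeneous of degree $d$, we obtain the stated convergence
against products of compactly supported continuous functions. The limit
is a probability measure, so the convergence holds in law.
\end{proof}

\section{Proofs of the main results}
\label{s:proofs}

We call a diagram $(\alpha,\phi\alpha)$ \textit{rigid} if it satisfies
the following three conditions.
\begin{enumerate}
\item Its Hempel distance exceeds $2g$.
\item The function $(a,b)\mapsto i(a,\phi b)$ on pairs of cut systems of
$H$ attains its minimum at exactly one pair.
\item Its four symmetric copies are distinct.
\end{enumerate}
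Symmetric copies of a rigid diagram are rigid. By
Theorem~\ref{th:distance}, a rigid diagram is minimal if and only if the
pair in~(2) is $(\alpha,\alpha)$. In that case its manifold has exactly
four minimal diagrams.

\begin{Proposition}
\label{pr:rigid}
Let $\phi_k\in\bigcup_ND_N$ satisfy $n_{\phi_k}\to\infty$,
$x_{\phi_k}\to x$ and $y_{\phi_k}\to y$. Suppose that $x,y\in\Sigma$ are
generic and that $y\notin\Gamma^\pm x$. Then for all large $k$ the
diagram $(\alpha,\phi_k\alpha)$ is rigid, and it is minimal if and only
if $x$ and $y$ are both taut.
\end{Proposition}

\begin{proof}
Lemma~\ref{lm:rank1} applies with $L_k=n_{\phi_k}$ and $a_0=\alpha$.

(1) We use the argument of~\cite{Hempel}. Suppose that the distance
stays bounded along a subsequence. Then there are sequences of curves
$c_k^0,\dots,c_k^h$, with $h$ fixed and $i(c_k^j,c_k^{j+1})=0$, such
that $c_k^0=\phi_kb_k$ and both $b_k$ and $c_k^h$ are meridians. We may
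assume that $b_k/\|b_k\|\to b\in\cD$ and that each $[c_k^j]$ converges.
Since $y$ is generic, $i(y,b)>0$, and~\eqref{eq:contract} gives
$[c_k^0]\to[x]$. By unique ergodicity and induction on $j$, we get
$[c_k^j]\to[x]$ for every $j$. For $j=h$ this gives $x\in\cD$, a
contradiction.

(2) By~\eqref{eq:proper} and~\eqref{eq:rank1},
\begin{equation}
\label{eq:uniform}
i(a,\phi_kb)=(1+o(1))\,n_{\phi_k}\,i(a,x)\,i(y,b),
\end{equation}
uniformly over meridians and cut systems $a,b$ of $H$. Among pairs of
cut systems of $H$, the product $i(a,x)\,i(y,b)$ is smallest only at
$(a(x),a(y))$. By~\eqref{eq:proper}, it is bounded by any given constant
on only finitely many pairs. So for large $k$ the same pair is the
unique minimizer of $i(a,\phi_kb)$. By Proposition~\ref{pr:taut}, it
equals $(\alpha,\alpha)$ exactly when $x$ and $y$ are taut.

(3) Suppose that two symmetric copies coincide for infinitely many $k$.
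Then either $y_{\phi_k}=\psi_kx_{\phi_k}$ with $\psi_k\in\Gamma^\pm$, or
$x_{\phi_k}=\psi_kx_{\phi_k}$ with $\psi_k\in\Gamma^\pm\setminus\Gamma$.
By proper discontinuity, $\psi_k$ is constant along a subsequence. In
the limit, either $y\in\Gamma^\pm x$ or $x$ has nontrivial stabilizer.
Both are excluded.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:count}, \ref{th:minimal}
and~\ref{th:covers}]
By Skorokhod's representation theorem, we can realize the uniform
elements $\phi_N\in D_N$ on one probability space so that the
convergence in Theorem~\ref{th:independence} holds almost surely. Almost
surely $r>0$, both $x$ and $y$ are generic, and $y\notin\Gamma^\pm x$.
So Proposition~\ref{pr:rigid} applies.

It follows that all but $o(N^d)$ diagrams with at most $N$ crossings are
rigid. It also follows that the indicator of the event that $\phi_N$ is
minimal converges almost surely to the indicator of $\{x,y\in T\}$.
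By~\eqref{eq:sigmaT} and independence, this event has probability
$(\tau_g/u_g)^2$. This proves Theorem~\ref{th:minimal}.

Each manifold in $\cM_g(N)$ has a minimal diagram with at most $N$
crossings, and different manifolds have different diagrams. Hence all
but $o(N^d)$ of the manifolds have a rigid minimal diagram. Each of
these has exactly four minimal diagrams. By Theorem~\ref{th:distance},
it is hyperbolic and has Heegaard genus $g$.
Using~\eqref{eq:diagrams}, we obtain
\[
\card\cM_g(N)\sim
\frac14\cdot\Big(\frac{\tau_g}{u_g}\Big)^2\cdot e_g\frac{u_g^2}{v_g}\,N^d
=\frac{e_g}{4}\cdot\frac{\tau_g^2}{v_g}\,N^d ,
\]
which is~\eqref{eq:main}.

The same argument compares two laws on $\cM_g(N)$: the uniform one, and
that of $M_{\phi_N}$ conditioned on $\phi_N$ being minimal. Their total
variation distance tends to zero. The limit $\gamma$ of $\bar\phi_N$ is
uniform in $G$ and independent of $(x,y)$, so it remains uniform after
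conditioning on $\{x,y\in T\}$. This proves Theorem~\ref{th:covers}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:teich}]
Put $E(z)=\Ext_X(z)^{1/2}$, where $\Ext_X$ is the extremal length. We
use the duality $E(z)=\max_{E(a)=1}i(a,z)$ from~\cite{GM} and
Kerckhoff's formula $e^{\dist(X,\psi X)}=\max_{E(b)=1}E(\psi b)$
from~\cite{Ker80}. Together they give
\begin{equation}
\label{eq:dist}
e^{\dist(X,\psi X)}=\max\{i(a,\psi b)\ :\ E(a)=E(b)=1\}.
\end{equation}
In particular, $i(\alpha,\psi\alpha)\le E(\alpha)^2e^{\dist(X,\psi X)}$.
So every manifold with $t_X(M)\le R$ belongs to $\cM_g(N)$, where
$N=E(\alpha)^2e^R$.

Choose a finite set $\Phi$ of meridians which fill $S$. The function
$h\mapsto\max_{a\in\Phi}\|ha\|$ is proper on $\cH$.
By~\eqref{eq:proper}, for generic $x$ the function $h\mapsto E(hx)$ is
then proper as well. Put $\theta(x)=\min_{h\in\cH}E(hx)>0$.

Consider a sequence $\phi_k$ as in Proposition~\ref{pr:rigid}. For fixed
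$h,h'\in\cH$, relations~\eqref{eq:rank1} and~\eqref{eq:dist} give
\[
e^{\dist(X,\,h\phi_kh'X)}/n_{\phi_k}\to E(hx)\,E(h'^{-1}y).
\]
On the other hand, by~\eqref{eq:dist}, \eqref{eq:uniform}
and~\eqref{eq:proper}, there is $c>0$ such that for all large $k$ and
all $h,h'\in\cH$
\[
e^{\dist(X,\,h\phi_kh'X)}/n_{\phi_k}\ge
c\,\max_{a\in\Phi}\|h^{-1}a\|\cdot\max_{b\in\Phi}\|h'b\| .
\]
Thus only finitely many pairs $(h,h')$, independent of $k$, compete for
the minimum of the left-hand side. This minimum therefore tends to
$\theta(x)\theta(y)$.

Fix $\iota\in\Gamma^\pm\setminus\Gamma$. For large $k$,
Theorem~\ref{th:distance} shows that the gluing maps of $M_{\phi_k}$
are the elements of $\cH\phi_k^{\pm1}\cH$ and of
$\cH\,\iota\phi_k^{\pm1}\iota^{-1}\cH$. Inversion does not change
$\dist(X,\psi X)$, and conjugation by $\iota$ replaces $(x,y)$ by
$(\iota x,\iota y)$. Hence
\[
e^{t_X(M_{\phi_k})}/n_{\phi_k}\ \longrightarrow\
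\Theta(x,y):=\min\big\{\theta(x)\theta(y),\ \theta(\iota x)\theta(\iota y)\big\}.
\]
For $x\in T$ and $h\in\cH$ we have
$E(\alpha)E(hx)\ge i(h^{-1}\alpha,x)\ge1$, and the same holds with
$\iota x$ in place of $x$. So $\Theta\ge E(\alpha)^{-2}$ on $T\times T$.

In the almost sure realization used above, $e^{t_X(M_{\phi_N})}/N$ tends
to $r\,\Theta(x,y)$. The condition $t_X\le R$ becomes
$r\le E(\alpha)^{-2}\Theta(x,y)^{-1}$ in the limit, and equality has
probability zero. Since $r^d$ is uniform in $(0,1]$ and
$N^d=E(\alpha)^{2d}e^{dR}$, the number of manifolds with $t_X\le R$ is
asymptotic to $C_{g,X}\,e^{dR}$, where
\begin{equation}
\label{eq:CgX}
C_{g,X}=\frac{C_g}{\sigma(T)^2}\int_{T\times T}
\Theta(x,y)^{-d}\,d\sigma(x)\,d\sigma(y)\in(0,\infty).
\end{equation}
The limiting condition involves only $(r,x,y)$, which is independent of
$\gamma$. So the conclusion of Theorem~\ref{th:covers} holds here too.
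\end{proof}

\section{Explicit count in genus two}
\label{s:genus2}

A trivalent paired graph for $g=2$ has four vertices and four faces. We
determine which of these graphs contribute to $\tau_2$.

A graph with a bridge carries no taut metric. Indeed, some face
$f_j^\pm$ runs along both sides of the bridge. Deleting the bridge
splits the boundary of this face into two closed walks, both shorter
than $w_j$. One of them has $\kappa_j=1$, so it contains an embedded
cycle separating $f_j^+$ from $f_j^-$.

Two graphs without bridges remain. The first is a cycle of length four
with two opposite edges doubled. Its faces are two bigons and two
quadrilaterals. The total perimeter of the quadrilaterals exceeds that
of the bigons, so the bigons must be paired with each other. The
equalities of perimeters then force both bigons to have the same side
lengths $s$ and $t$, and each quadrilateral to contain one side of each
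length. If $w$ is the perimeter of a quadrilateral, there are cycles of
lengths $w+s-t$ and $w-s+t$ separating the two quadrilaterals. Tautness
forces $s=t$, so this graph contributes zero.

The second graph is the tetrahedron. Its three pairings are isomorphic,
and each has four automorphisms. The equalities of perimeters say that
the edges $f_1^+\cap f_2^+$ and $f_1^-\cap f_2^-$ have a common length
$s$, and that $f_1^+\cap f_2^-$ and $f_1^-\cap f_2^+$ have a common
length $t$. The other two edges have lengths $w_1-s-t$ and $w_2-s-t$.
Thus $(s,t,w_1,w_2)$ are integral coordinates.

Apart from the boundaries of faces, exactly two cycles separate paired
faces. They have lengths $w_1+w_2-2s$ and $w_1+w_2-2t$, and each of them
separates both pairs. The metric is therefore taut if and only if
$s,t\le\frac12\min(w_1,w_2)$. We obtain
\[
\tau_2=\frac14\int_{w_1+w_2\le1}w_1w_2\,\frac{\min(w_1,w_2)^2}{4}\,dw_1dw_2
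=\frac1{16}\cdot\frac16\cdot2\int_0^{1/2}w^3(1-w)\,dw=\frac1{5120}\,.
\]

To compute $u_2$, we use the leading term $\frac14(b_1^2+\dots+b_4^2)$
of the count of genus zero ribbon graphs with integer edge lengths and
four labeled faces of perimeters $b_1,\dots,b_4$ with even sum;
see~\cite{DGZZ2}. A pairing of four faces has eight labelings, so
\[
u_2=\frac18\int_{w_1+w_2\le1}w_1w_2\,\frac{w_1^2+w_2^2}{2}\,dw_1dw_2=\frac1{960}\,.
\]
Finally, $\Vol\cQ_2=\pi^6/15$ by~\cite{DGZZ2}, and~\eqref{eq:v} gives
$v_2=\pi^6/276480$. Hence
\[
\frac{\tau_2}{u_2}=\frac3{16}\,,
\qquad
C_2=\frac24\cdot\frac{276480}{5120^2\,\pi^6}=\frac{27}{5120\,\pi^6}\,.
\]
This proves~\eqref{eq:C2} and gives the value $9/256$ in
Theorem~\ref{th:minimal}.

\end{document}
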